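\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Surfaces Locally Determined by Their Metrics]{Smooth Surfaces Which Are Locally Determined by Their Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth surfaces in $\R^3$, arbitrarily close to a cylinder, on which a given point has arbitrarily small rigid neighborhoods: every $C^2$ isometric immersion of such a neighborhood is congruent to the original one. The set of these points may contain any closed nowhere dense set, and it never has interior. We also obtain an open set of smooth discs whose generic member cannot be bent, and a smooth function for which the prescribed Gaussian curvature equation has exactly one local solution, up to a sign and a constant. The proofs combine an energy estimate for equations of mixed type with a counting argument.
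\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

How much of the shape of a surface is determined by its metric? A closed convex surface is determined completely. A small piece of a surface, on the other hand, is expected to have many different shapes with the same metric. Whether this is always so is a classical question, the uniqueness half of the local isometric embedding problem. Analytically, it concerns the number of local solutions of the Darboux equation
\begin{equation}\label{darboux}
\det\nabla^2z=K(1-|\nabla z|^2),
\end{equation}
which is satisfied by each height function $z$ of the surface. Here $K$ is the Gaussian curvature, and the Hessian, determinant, and norm are those of the given metric. The same question may be asked for the equation of a graph with prescribed curvature,
\begin{equation}\label{pgc}
\det\partial^2z=K(1+|\partial z|^2)^2 .
\end{equation}

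Local solutions exist when $K\neq0$, when $K\geq0$ \cite{Lin1}, and under various conditions on the way in which $K$ changes sign (see \cite{Han}, \cite{HanHong}, \cite{HanKhuri}, \cite{Khuri2}, \cite{Lin2}). These constructions contain free parameters, and so produce many solutions. At the other extreme, following earlier counterexamples for metrics of low regularity \cite{NY} and for related Monge-Amp\`ere equations \cite{Khuri1}, a smooth metric with no smooth local isometric immersion has recently been found \cite{OpenAI}. As for uniqueness, the best known result is that of Efimov \cite{Efimov}. Building on work of Hopf and Schilt \cite{HopfSchilt}, he found analytic surfaces with a planar point of high order, no neighborhood of which admits a nontrivial continuous bending through analytic surfaces. His surfaces are still not determined by their metrics, since the Cauchy-Kovalevskaya theorem supplies other realizations. Later work on planar points is surveyed in \cite{Sabitov}; see also \cite{Meziani} for nonrigidity at such points in classes of finite smoothness. The classical rigid surfaces with boundary \cite{Nirenberg2} are large, in that they carry total positive curvature $4\pi$. We know of no earlier example of a surface which is locally determined by its metric.

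Let $X$ be a smooth immersion of a surface in $\R^3$. Call a subset $U$ of the surface \textit{rigid} if every $C^2$ isometric immersion of an open set containing $U$ agrees on $U$ with $X$, up to an isometry of $\R^3$. We say that $X$ is \textit{locally rigid} at $p$ if $p$ has arbitrarily small rigid neighborhoods. We will prove

\begin{theorem}\label{thm1}
Let $E$ be a closed nowhere dense subset of $D=(-1,1)^2$. Every neighborhood in $C^\infty(\overline D,\R^3)$ of the parabolic cylinder $(s_1,s_2,s_1^2/2)$ contains an embedding which is locally rigid at each point of $E$, and for which $D$ itself is rigid.
\end{theorem}

Thus there is a smooth metric which has exactly one local isometric embedding in $\R^3$. The surface has no planar points, and the competing immersion need not be close to it, nor connected to it by a bending. The class $C^2$ cannot be replaced by $C^1$, by the Nash-Kuiper theorem. The set $E$ may occupy all but an arbitrarily small part of the area of $D$, but it cannot be allowed to have interior. Indeed, the points near which $K\neq0$ or $K\equiv0$ are dense on any surface, and at such points the classical existence theorems yield many noncongruent embeddings.

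In Theorem \ref{thm1} the curvature vanishes to infinite order on $E$, and we do not know whether finite order is possible. If one asks only that a fixed piece of surface cannot be bent, then no degeneracy is needed. The surfaces in the next theorem have curvature changing sign cleanly along one closed curve, and no condition is imposed at their boundary.

\begin{theorem}\label{thm2}
There is a nonempty open set of smooth embeddings of the closed disc in $\R^3$, in which a residual set of $X$ have the following property. Every $C^2$ immersion which is isometric to $X$ and sufficiently $C^2$ close to $X$ is congruent to $X$. In particular, every continuous bending of $X$ in the class $C^2$ is trivial.
\end{theorem}

\begin{theorem}\label{thm3}
There is a smooth function $K$ near the origin of $\R^2$ such that (\ref{pgc}) has a smooth solution $z$, and every $C^2$ solution defined near the origin equals $\pm z+\mathrm{const}$ near the origin.
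\end{theorem}

Behind these results is a fact about linear equations of mixed type. In an open set $\Omega$ of the $(a,y)$-plane consider the operator $\dv(A\nabla w)$, where $A$ is the symmetric matrix given by
\begin{equation}\label{form}
A(\eta,\eta)=\alpha(\eta_y+\beta\eta_a)^2+\kappa\eta_a^2,\qquad \alpha>0,\qquad \alpha,\beta,\kappa\in C^1(\Omega).
\end{equation}
It is elliptic where $\kappa>0$ and hyperbolic where $\kappa<0$. Put $Y=\partial_y+\beta\partial_a$, and let $t\in C^1(\Omega)$ satisfy $Yt=0$ and $t_a>0$. Our hypothesis will be
\begin{equation}\label{cond}
t\kappa_a>0\quad\text{at all points where}\quad \kappa=Y\kappa=0 .
\end{equation}
The model is $w_{yy}+((a^2+y^2-1)w_a)_a$ with $t=a$. Closed boundary value problems for mixed type equations are known to be well-posed in certain classes \cite{Khuri2}, \cite{LMP}. We exploit the opposite phenomenon, discovered in transonic flow by Morawetz \cite{Morawetz}, that an enclosed hyperbolic region can overdetermine regular solutions.

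\begin{theorem}\label{thm4}
Suppose that $H=\{\kappa\leq0\}$ is compact and that (\ref{cond}) holds. Let $B$ be an open disc with $\overline B\subset\{\kappa<0\}$, whose center $P$ satisfies $t(P)=0$. Then there exist a concentric disc $B'\subset B$, a compact set $\Sigma\subset\{\kappa>0\}$, and constants $\delta,C>0$ with the following property. If $\widetilde A$ is symmetric and within $\delta$ of $A$ in the Lipschitz norm, and if $w\in C^{1,1}(\Omega)$ satisfies $\dv(\widetilde A\nabla w)=0$ outside $B'$, then
\begin{equation}\label{est}
\|\nabla w\|_{L^2(H\setminus B)}\leq C\|\nabla w\|_{L^2(\Sigma)} .
\end{equation}
\end{theorem}

Nothing is assumed inside $B'$. Hence if two nearby solutions of (\ref{darboux}) nearly agree on $\Sigma$, they nearly agree all around $B$, even if their metrics differ in $B'$. By elliptic regularity there are few possibilities for a solution on $\Sigma$, whereas there are many ways to perturb the surface in $B'$. Comparing the two numbers will show that on a generic surface a competing immersion must have the same asymptotic directions as the original, and therefore the same second fundamental form up to sign.

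Several ingredients come from earlier work. Sequences of small regions of negative curvature, and closed curves along which the Hessian cannot vanish, appear in the counterexamples cited above. The partial Legendre transform is a standard tool \cite{Schulz}. Theorem \ref{thm4} is proved by the multiplier method of Friedrichs \cite{Friedrichs}, with a vector field along which the curvature increases, as in \cite{Han} and \cite{Khuri2}. The counting uses metric entropy in the sense of \cite{KT}. Finally, Theorem \ref{thm1} is related to the nonexistence theorem of \cite{OpenAI} much as Nirenberg's equation with only constant solutions \cite{Nirenberg3} is related to Lewy's unsolvable equation. We make no use of that theorem.

In Section \ref{sec2} the Darboux equation is put into divergence form. Section \ref{sec3} contains the proof of Theorem \ref{thm4} and some uniqueness lemmas, and Section \ref{sec4} contains the counting argument. Theorems \ref{thm1}--\ref{thm3} are proved in Section \ref{sec5}. Two auxiliary proofs are left to an appendix, Section \ref{sec6}.

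\section{Choosing the Variables}\label{sec2}

Let $X$ be a $C^2$ isometric immersion of a smooth metric $g$, with unit normal $n$ and second fundamental form $\II$. The Gauss equation $\det\II=K$ remains valid in this class \cite{HW}. For a unit vector $e$, the height function $z=\langle X,e\rangle$ satisfies
\begin{equation}\label{height}
\nabla^2z=\langle n,e\rangle\II,\qquad \langle n,e\rangle^2=W:=1-|\nabla z|^2,
\end{equation}
and hence (\ref{darboux}). Two such immersions of a connected surface with the same $\II$ are congruent, since their frames solve the same linear ODE along every curve.

By a \textit{geodesic chart} we mean coordinates on a rectangle in which
\[
g=dx^2+G^2dy^2,\qquad G(0,y)=1,\qquad G_x(0,y)=0 .
\]
Then $G_{xx}=-KG$. Such a chart is determined by an orthonormal frame at its center, and depends continuously on $g$. Let $z\in C^{1,1}$, and suppose that $z_{xx}$ and $W$ have positive lower bounds. Put
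\[
a=z_x,\qquad b=z_y/G,\qquad \Phi(x,y)=(a,y),\qquad v=ax-z .
\]
The map $\Phi$ is bi-Lipschitz, and we regard the \textit{Legendre transform} $v$ as a function of $(a,y)$. Then $v_a=x$ and $v_y=-z_y$. Thus $v\in C^{1,1}$, and $v\in C^2$ if $z\in C^2$. The second derivatives of $v$ are smooth functions of those of $z$ at the corresponding point. Therefore a function which is $C^{1,1}$ close to a fixed $z\in C^2$ has a Legendre transform which is $C^{1,1}$ close to $v$ on compact sets.

Define
\[
F(a,y,v_a,v_y)=-\frac1{\sqrt W}\left(G_x,\ \frac{b}{1-a^2}\right),
\]
where $G$ and $G_x$ are evaluated at $(v_a,y)$, $b=-v_y/G$, and $W=1-a^2-b^2$. Write $\mathcal D(z)=\det\nabla^2z-KW$.

\begin{lemma}\label{legendre}
We have
\begin{equation}\label{divform}
\dv F(a,y,\nabla v)\,da\wedge dy=-W^{-3/2}G\,\mathcal D(z)\,dx\wedge dy .
\end{equation}
The Jacobian $F'$ of $F$ with respect to $(v_a,v_y)$ is the matrix (\ref{form}) with
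\begin{equation}\label{coeff}
\alpha=G^{-1}W^{-3/2},\qquad \beta=bG_x,\qquad \kappa=KGW^{-1/2}.
\end{equation}
If $z\in C^2$ solves (\ref{darboux}), then $\Phi$ pulls back the null covectors of $F'$ to the covectors annihilating null directions of $\nabla^2z$. Where $K=0$, it maps the kernel of $\nabla^2z$ to the direction of $Y$.
\end{lemma}

\begin{proof}
In the orthonormal frame $\partial_x$, $G^{-1}\partial_y$ the Hessian has components
\[
z_{11}=a_x,\qquad z_{12}=b_x=G^{-1}(a_y-G_xb),\qquad z_{22}=G^{-1}(b_y+G_xa).
\]
Hence
\[
G\mathcal D(z)\,dx\wedge dy=da\wedge db+G_x(a\,da+b\,db)\wedge dy+WG_{xx}\,dx\wedge dy .
\]
Divide by $W^{3/2}$ and use $\partial_b(bW^{-1/2})=(1-a^2)W^{-3/2}$ to obtain (\ref{divform}). Since $\partial b/\partial v_a=-bG_x/G$ and $\partial b/\partial v_y=-1/G$, differentiation gives (\ref{coeff}).

The pullback $\xi$ of a covector $\eta$ has components $\xi_1=z_{11}\eta_a$ and $\xi_2=z_{12}\eta_a+G^{-1}(\eta_y+\beta\eta_a)$. For a solution it follows that
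\[
z_{22}\xi_1^2-2z_{12}\xi_1\xi_2+z_{11}\xi_2^2=\alpha^{-1}G^{-2}z_{11}F'(\eta,\eta).
\]
Lastly $da-\beta\,dy$, which annihilates $Y$, pulls back to $\nabla^2z(\partial_x,\cdot)$.
\end{proof}

If $v_1$ and $v_2$ are $C^1$ close, then their difference $w=v_1-v_2$ satisfies
\begin{equation}\label{diff}
\begin{gathered}
\dv(\widetilde A\nabla w)=\dv F(a,y,\nabla v_1)-\dv F(a,y,\nabla v_2),\\
\widetilde A=\int_0^1F'(a,y,\nabla v_2+\theta\nabla w)\,d\theta .
\end{gathered}
\end{equation}
The advantage of these variables is that $\widetilde A$ involves only first derivatives. It is Lipschitz for $C^{1,1}$ functions, and $C^1$ for $C^2$ functions.

Let $g$ be a smooth metric on a closed disc $\Delta$. We say that $g$ has an \textit{island} $H$ if $H=\{K\leq0\}$ is a topological closed disc in the interior of $\Delta$, with $K<0$ inside $H$ and $dK\neq0$ on $\partial H$. A solution $z\in C^2(\Delta)$ of (\ref{darboux}) will be called \textit{aligned} if there is a geodesic chart containing $H$, with closure in the interior of $\Delta$, such that:
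\begin{itemize}
\item[(i)] $z_{xx}>0$ and $W>0$ on the closure of the chart;
\item[(ii)] for $A=F'(a,y,\nabla v)$, the integral curves of $Y$ through $\Phi(H)$ reach the line $y=0$;
\item[(iii)] for some constant $a_0$, the solution of $Yt=0$, $t(a,0)=a-a_0$ satisfies (\ref{cond}).
\end{itemize}
By compactness of $\partial H$, these conditions persist under small changes of $a_0$, of $g$ in $C^\infty$, and of the solution $z$ in $C^2$. The next lemma shows that on a small round island any solution with nearly constant Hessian of rank one is aligned, whatever the direction of its kernel.

\begin{lemma}\label{small}
Let $r_j\to0$, and let $g_j$ be smooth metrics on $\Delta_j=\{|s-c_j|\leq\sqrt{r_j}\}$, uniformly positive and bounded in $C^6$, with islands $\{|s-c_j|\leq r_j\}$. Suppose that positive multiples of $K_j(c_j+r_js)$ converge to $|s|^2-1$ in $C^1_{loc}(\R^2)$. Let $z_j\in C^2(\Delta_j)$ solve (\ref{darboux}). Assume that, uniformly on $\Delta_j$, $\nabla z_j\to0$ and $\nabla^2z_j$ tends to a constant nonnegative matrix of rank one. Then $z_j$ is aligned for large $j$.
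\end{lemma}

\begin{proof}
It is enough to treat subsequences along which $g_j(c_j)$ converges. Take the geodesic chart centered at $c_j$ with $\partial_y$ in the kernel of the limiting matrix. Restrict it to $|x|,|y|<Lr_j$, where $L$ is a large constant. Then $(z_j)_{xx}$ tends to some $\lambda>0$, and the other second derivatives tend to zero. Rescale by
\[
x=r_j\hat x,\qquad y=r_j\hat y,\qquad a=a_0+\lambda r_j\hat a,\qquad a_0=(z_j)_x(0,0).
\]
In the new variables $\Phi$ tends to the identity and $\beta\to0$, both in $C^1$. Hence (ii) holds, and $t/(\lambda r_j)\to\hat a$. By (\ref{coeff}), positive multiples of $\kappa$ converge in $C^1$ to $q(\hat a,\hat y)-1$, for a positive definite quadratic form $q$. At any limit of points with $\kappa=Y\kappa=0$ we have $q=1$ and $q_{\hat y}=0$, so that $\hat aq_{\hat a}=2$ by Euler's identity. This gives (\ref{cond}) for large $j$.
\end{proof}

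\section{Proof of Theorem \ref{thm4}}\label{sec3}

Let $A$ be Lipschitz and symmetric, $w\in C^{1,1}$, and $V$ a Lipschitz vector field. If $V$ or $w$ has compact support, integration by parts yields
\begin{equation}\label{mult}
\int(Vw)\dv(A\nabla w)=\int Q_V(\nabla w),
\end{equation}
where
\[
Q_V(\eta)=\tfrac12(\dv V)A(\eta,\eta)+\tfrac12(VA)(\eta,\eta)-A^{ij}\eta_j(\partial_iV^k)\eta_k .
\]
If $V=\psi(\tau)T$ for a function $\tau$ and a vector field $T$, then
\begin{equation}\label{split}
\begin{gathered}
Q_V=\psi(\tau)Q_T+\psi'(\tau)\mathcal E_{T,\tau},\\
\mathcal E_{T,\tau}(\eta)=\tfrac12(T\tau)A(\eta,\eta)-A(\eta,d\tau)\,\eta(T).
\end{gathered}
\end{equation}

Now let $A$ be as in Theorem \ref{thm4}. We shall use two multipliers, one for each end of $H$. By (\ref{cond}) there is $\delta_0>0$ such that $|t|>\delta_0$ wherever $\kappa=Y\kappa=0$. For a large constant $C_0$ we then have
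\[
\pm\kappa_a+C_0(Y\kappa)^2>0\quad\text{on the compact set}\quad\{\kappa=0,\ \pm t\geq-\delta_0\}.
\]
Approximate $C_0Y\kappa$ uniformly by a smooth function, and cut it off outside a thin neighborhood of $\{\kappa=0\}$. This produces a smooth function $c$ with $c^2|\kappa|<\alpha$ on $H$, such that the $C^1$ fields $T_\pm=\pm\partial_a+cY$ satisfy
\begin{equation}\label{incr}
T_\pm\kappa>0\quad\text{on}\quad\{\kappa=0,\ \pm t\geq-\delta_0\}.
\end{equation}
Since $Yt=0$, a calculation gives
\begin{equation}\label{flux}
\mathcal E_{T_\pm,\pm t}(\eta)=\tfrac12t_a\left[\alpha\,\eta(Y)^2-\kappa\eta_a^2\mp2c\kappa\,\eta_a\eta(Y)\right].
\end{equation}
This is positive definite where $\kappa<0$. Where $\kappa=0$ it is nonnegative, and vanishes only if $\eta(Y)=0$. In that case $A\eta=0$, so that
\begin{equation}\label{null}
Q_{T_\pm}(\eta)=\tfrac12(T_\pm\kappa)\eta_a^2 .
\end{equation}

Choose $\chi\in C_c^\infty(B)$ with $0\leq\chi\leq1$ and $\chi(P)=1$, and set
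\[
t_\pm=\pm t+\delta_1(1-2\chi),\qquad \mathcal E_\pm=\mathcal E_{T_\pm,t_\pm}.
\]
Here $0<\delta_1<\delta_0$ is so small that $\mathcal E_\pm$ is positive definite on $\overline B$. Outside $B$ it is given by (\ref{flux}). By (\ref{incr}), (\ref{null}), and compactness, there is $\Lambda>0$ such that
\begin{equation}\label{pos}
Q_{T_\pm}+\Lambda\mathcal E_\pm\ \text{ is positive definite on }\ H\cap\{t_\pm\geq0\}.
\end{equation}
Let $\psi(\tau)=\max(\tau,0)^2e^{\Lambda\tau}$, so that $\psi'\geq\Lambda\psi$, and define the $C^1$ field
\[
V=\psi(t_+)T_++\psi(t_-)T_- .
\]
Both $t_+$ and $t_-$ are negative at $P$, so $V$ vanishes on a disc $B'$ about $P$. Outside $B$ at least one of them is positive. Hence $Q_V$ is positive definite on the compact set $H\setminus B$, by (\ref{split}) and (\ref{pos}).

Keep $V$ fixed, and replace $A$ by $\widetilde A$. If $\delta$ is small, $Q_V$ remains uniformly positive definite on a fixed neighborhood $U$ of $H\setminus B$. On $\overline B$ both (\ref{pos}) and the positivity of $\mathcal E_\pm$ persist, so $Q_V\geq0$ there. Take $\chi_1\in C_c^\infty(U\cup B)$, nonnegative and equal to $1$ near $H$, and let $\Sigma$ be the support of $\nabla\chi_1$. Apply (\ref{mult}) with $\widetilde A$ and the field $\chi_1V$. The left-hand side vanishes, and the terms containing $\nabla\chi_1$ are bounded by $C\|\nabla w\|^2_{L^2(\Sigma)}$. This gives (\ref{est}), and proves Theorem \ref{thm4}.

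\medskip

Using only one of the two multipliers gives a uniqueness statement.

\begin{lemma}\label{oneside}
Let $A$ have the form (\ref{form}) with $H=\{\kappa\leq0\}$ compact, and let $t\in C^1$ satisfy $Yt=0$, $t_a>0$. Suppose that $\kappa_a>0$ wherever $\kappa=Y\kappa=0$ and $t\geq0$. If $w\in C^2$ vanishes outside $H$ and $\dv(A\nabla w)=0$ in $\{t>0\}$, then $w=0$ in $\{t>0\}$.
\end{lemma}

\begin{proof}
Construct $T_+$ and $\psi$ as above with $\delta_0=\delta_1=0$, and use $V=\psi(t)T_+$ in (\ref{mult}). We find that $\nabla w=0$ in $\{t>0\}$. Now integrate in the direction of increasing $a$ until leaving $H$.
\end{proof}

We also need to continue solutions into the elliptic region. The following lemma is proved in the Appendix.

\begin{lemma}\label{uc}
Let $A$ be a symmetric $C^1$ matrix near a point $P$ of a smooth arc. Suppose that $A$ is positive definite on one open side of the arc, and that $A(\nu,\nu)>0$ for the conormal $\nu$ at $P$. If $w\in C^2$ solves $\dv(A\nabla w)=0$ near $P$ and vanishes on the other side, then $w=0$ near $P$.
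\end{lemma}

These two lemmas have the following geometric consequences. In both of them $X$ is a smooth immersion, and $X'$ is a $C^2$ immersion with the same metric and with second fundamental form $\II'$.

\begin{lemma}\label{cont}
Suppose that $\II'=\II$ on one side of a smooth arc through $p$. Then $\II'=\II$ near $p$ in each of the following cases:
\begin{itemize}
\item[(a)] $K(p)>0$;
\item[(b)] the arc is $\{K=0\}$, the given side is $\{K<0\}$, $dK(p)\neq0$, and the kernel of $\II(p)$ is a line transverse to the arc.
\end{itemize}
\end{lemma}

\begin{proof}
After an isometry of $\R^3$ we have $X'=X$ on the given side. Choose $e=\pm n(p)$ and a geodesic chart at $p$ so that the height functions satisfy $z'_{xx}=z_{xx}>0$ at $p$. The difference $w$ of their Legendre transforms vanishes on one side of a smooth arc, and $\dv(\widetilde A\nabla w)=0$ by (\ref{divform}) and (\ref{diff}). On the closure of that side $\det\widetilde A=K/W^2$. Since $\widetilde A\in C^1$, in both cases $\widetilde A$ is positive definite on the other side, near $\Phi(p)$. The arc is noncharacteristic by Lemma \ref{legendre}. So Lemma \ref{uc} gives $z'=z$ near $p$, and (\ref{height}) gives $\II'=\II$.
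\end{proof}

\begin{lemma}\label{fill}
Suppose that $X:\Delta\to\R^3$ has an island $H$ and an aligned height function. If $X'=X$ on $\Delta\setminus H$, then $X'=X$ on $\Delta$.
\end{lemma}

\begin{proof}
Let $z=\langle X,e\rangle$ be aligned, with $v$, $A$, $t$ as in the definition. These are smooth, and we view $t$ also as a function near $H$ by means of $\Phi$. Put $z'=\langle X',e\rangle$. By (\ref{height}) it suffices to show that $z'=z$.

Suppose not, and let $t_0$ be the maximum of $t$ on the support of $z'-z$. Replacing $x$ by $-x$ if necessary, we may assume $t_0\geq0$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$, and set
\[
z^\delta=z+\chi\big((t-t_0)/\delta\big)(z'-z).
\]
The $C^2$ function $z'-z$ vanishes for $t\geq t_0$. Hence as $\delta\to0$, the difference $z^\delta-z$ is $o(1)$ in $C^2$ and $o(\delta)$ in $C^1$. The same is then true of the difference $w$ of the Legendre transforms, and $w=0$ outside $\Phi(H)$.

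The matrix $\widetilde A$ in (\ref{diff}) therefore equals $A$ outside $\Phi(H)$, and differs from $A$ by $o(1)$ in $C^1$ and by $o(\delta)$ in $C^0$. Write it in the form (\ref{form}), and define $\widetilde t$ as in (iii). Then $\{\widetilde\kappa\leq0\}=\Phi(H)$ and $\widetilde t=t+o(\delta)$. Moreover $\dv(\widetilde A\nabla w)=0$ where $\widetilde t>t_0-\delta/2$, because $z^\delta=z'$ at the corresponding points. Since $t_0\geq0$, (\ref{cond}) and compactness show that for small $\delta$ Lemma \ref{oneside} applies with the function $\widetilde t-t_0+\delta/2$. Thus $w=0$ for $t>t_0-\delta/4$. Consequently $z'=z$ near $\{t=t_0\}$, contrary to the choice of $t_0$.
\end{proof}

\section{Generic Islands}\label{sec4}

Let $\mathcal X$ be an open subset of a closed affine subspace of $C^\infty(\Delta,\R^3)$, consisting of immersions whose metrics have an island. We assume that for $X\in\mathcal X$, the subspace contains $X+Z$ whenever $Z$ is smooth with compact support in $\{K<0\}$. Note that $\mathcal X$ is a Baire space.

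\begin{proposition}\label{generic}
A residual set of $X\in\mathcal X$ have the following property. For every aligned solution $z$ of (\ref{darboux}) there is a point of $\partial H$ at which the kernel of $\nabla^2z$ is transverse to $\partial H$, and such that $\nabla^2z$ is proportional to $\II$ at all nearby interior points of $H$.
\end{proposition}

The proof uses the following counting lemma, which is established in the Appendix.

\begin{lemma}\label{count}
Fix $M>0$, $c>0$, and a neighborhood $U$ of a compact set $\Sigma\subset\R^2$. For each small $h>0$ let $N\geq c/h$, and let functions $v_I$ be given for all subsets $I\subset\{1,\dots,N\}$. Suppose that for each $m$ they are bounded in $C^m(U)$, independently of $h$ and $I$. Then for small $h$ there exist $I$, $J$ with
\begin{equation}\label{pair}
|I\setminus J|\geq N/8,\qquad |\nabla v_I-\nabla v_J|\leq h^{M+2}\ \text{ on }\ \Sigma .
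\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{generic}]
Call a pair $(X,z)\in\mathcal X\times C^2(\Delta)$ \textit{bad} if $z$ is an aligned solution for the metric of $X$, and if for some chart and some $t$ as in (i)--(iii) there is an interior point $p$ of $H$, with $t(\Phi(p))=0$, at which $\nabla^2z$ is not proportional to $\II$.

Suppose that $X$ belongs to no bad pair, and let $z$ be aligned. The maximum and minimum of $t$ on $\Phi(H)$ are attained at boundary points with $Y\kappa=0$, where $\kappa_a>0$ and $\kappa_a<0$ respectively. By (\ref{cond}), $t$ changes sign on the boundary curve. So it vanishes at some boundary point, and there $Y\kappa\neq0$. Since a small constant may be added to $t$, the forms are proportional at all nearby interior points. Thus $X$ has the required property.

The space $\mathcal X\times C^2(\Delta)$ has a countable base. It is therefore enough to prove that each bad pair $(X_*,z_*)$ has a neighborhood $\mathcal U\times\mathcal O$ such that
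\begin{equation}\label{set}
\{X\in\mathcal U\mid\text{(\ref{darboux}) for the metric of $X$ has a solution in }\mathcal O\}
\end{equation}
is nowhere dense. Below, $c$ and $C$ denote positive constants depending only on the bad pair and its chart, and $\mu>0$ is a number which is small in terms of these constants.

\smallskip
\textit{Step 1. The neighborhood.} Let $\Phi_*$, $A$, $t$, $p$ belong to the bad pair, and let $\Omega$ be a small neighborhood of $\Phi_*(H)$. Put $P=\Phi_*(p)$, $A_0=A(P)$, and
\[
\ell(\xi)=G^{-2}(\II_{yy}\xi_x^2-2\II_{xy}\xi_x\xi_y+\II_{xx}\xi_y^2),
\]
with the coefficients of $X_*$ evaluated at $p$. Two indefinite binary forms with the same null directions are proportional. Hence by Lemma \ref{legendre} there is a covector $\omega$, with pullback $\xi$ under $D\Phi_*(p)$, such that
\begin{equation}\label{omega}
A_0(\omega,\omega)=0,\qquad \ell(\xi)\neq0 .
\end{equation}

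Choose a disc $B$ about $P$ whose double $2B$ has closure in $\{\kappa<0\}$. Take it so small that $A$, $D\Phi_*$, $G$, $W$, and $\II$ vary by less than $\mu$ over $2B$ and its preimage. Let $B'$, $\Sigma$, $\delta$ be given by Theorem \ref{thm4}.

Let $\mathcal O$ be the $C^2$ ball of radius $\delta_2$ about $z_*$. We take $\mathcal U$ and $\delta_2$ so small that the following holds for each $X\in\mathcal U$, in a geodesic chart of its metric close to the given one, and for all functions within $\delta_2$ of $z_*$ in $C^{1,1}$.
\begin{itemize}
\item Their Legendre transforms are defined on $\Omega$, and the matrix $\widetilde A$ of any two of them is within $\min(\delta,\mu)$ of $A$ in the Lipschitz norm.
\item On $\Phi^{-1}(2B)$ the quantities $D\Phi$, $G$, $W$, $\II$ are within $2\mu$ of the values at $p$ for the bad pair.
\item $\Phi$ maps a fixed neighborhood of $p$ into $\frac12B'$, and $\Phi^{-1}$ maps a fixed neighborhood of $\Sigma$ into a fixed compact subset of the chart on which $K>0$.
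\end{itemize}
Suppose, for a contradiction, that (\ref{set}) is dense in a neighborhood of some $X_0\in\mathcal U$. From now on the chart, $F$, and $\mathcal D$ refer to the metric $g_0$ of $X_0$.

\smallskip
\textit{Step 2. Many perturbations.} Let $\nu$ be the pullback of $da-\beta(P)dy$ under $D\Phi_*(p)$, normalized to have length one. In the $(x,y)$-plane fix a short segment through $p$ annihilated by $\nu$. For small $h$, place points $p_1,\dots,p_N$ along it with spacing $Rh$, where $R$ is a large constant. Then $N$ is comparable to $1/h$. Take a smooth $\varphi$ supported in the unit disc with $\int\varphi=1$. For $I\subset\{1,\dots,N\}$ set
\[
X_I=X_0+u_In_0,\qquad u_I=h^M\sum_{i\in I}\varphi\left(\frac{\cdot-p_i}{h}\right),
\]
where $n_0$ is the normal of $X_0$. Fix $M\geq5$ so large that, for small $h$, every $X_I$ lies in the closure of (\ref{set}). The symbols $O$ and $o$ will refer to $h\to0$, and may depend on all the choices made so far.

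Approximate $X_I$ by members of (\ref{set}), and pass to a $C^1$ limit of the corresponding solutions. By weak continuity of the Hessian determinant we obtain a function $z_I$, within $\delta_2$ of $z_*$ in $C^{1,1}$, which solves (\ref{darboux}) almost everywhere for the metric $g_I$ of $X_I$. Let $\Phi_I$, $v_I$ be the associated map and Legendre transform.

Near the preimage of $\Sigma$ we have $g_I=g_0$ and $K>0$. There the approximating solutions satisfy a uniformly elliptic equation in two variables, with a uniform $C^2$ bound. Nirenberg's interior $C^{2,\gamma}$ estimate \cite{Nirenberg1} and the Schauder estimates then bound all of their derivatives. Hence the $v_I$ satisfy the hypothesis of Lemma \ref{count}. Choose $I$, $J$ as in (\ref{pair}).

The metrics $g_I$ and $g_0$ agree outside the discs of radius $h$ about the points $p_i$, $i\in I$, so $\mathcal D(z_I)=0$ there. On each of these discs $g_I-g_0=O(h^{M-1})$ in $C^1$. The second fundamental forms of $X_I$ and $X_0$ differ by $\partial^2u_I+O(h^{M-1})$. By the Gauss equation, $\mathcal D(z_I)=(K_I-K_0)W+O(h^{M-1})$ therefore satisfies
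\begin{equation}\label{source}
\left|h^{2-M}\mathcal D(z_I)-W_*(\ell(\partial)\varphi)\left(\frac{\cdot-p_i}{h}\right)\right|\leq C\mu+o(1)
\end{equation}
on the $i$th disc, where $W_*>0$ is the value of $W$ for $z_*$ at $p$. The same holds for $J$. By (\ref{divform}) and (\ref{diff}),
\begin{equation}\label{fbound}
\dv(\widetilde A\nabla(v_I-v_J))=f,\qquad \|f\|\leq Ch^{M-1}\sqrt N,
\end{equation}
where $\|\cdot\|$ is the $L^2$ norm. The function $f$ is supported in $B'$, on the images of these discs under $\Phi_I$ and $\Phi_J$ respectively.

\smallskip
\textit{Step 3. Localization.} Theorem \ref{thm4} and (\ref{pair}) show that $\nabla(v_I-v_J)$ is $O(h^{M+2})$ in $L^2(2B\setminus B)$. Subtract from $v_I-v_J$ its mean over this annulus, and multiply by a cutoff function which equals $1$ on $B$. By the Poincar\'e inequality, we obtain a function $w$ with compact support in $2B$ such that
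\[
\dv(\widetilde A\nabla w)=f+f',\qquad \|f'\|=O(h^{M+2}).
\]

Put $\tau=\nu\cdot(\Phi_I^{-1}-p)$. This is a Lipschitz function on $2B$, whose differential is within $C\mu$ of a fixed positive multiple of $da-\beta(P)dy$. By (\ref{flux}), the form $\mathcal E_{\partial_a,\tau}$ for $\widetilde A$ is uniformly positive definite. Use $V=\pm e^{\pm\Lambda\tau}\psi(\pm\tau)\partial_a$ in (\ref{mult}), with $\Lambda$ large enough to absorb $Q_{\partial_a}$. For every nonnegative nondecreasing Lipschitz function $\psi$ this yields
\begin{equation}\label{local}
\int(\psi+\psi')(\pm\tau)|\nabla w|^2\leq C\int\psi(\pm\tau)|f+f'||\nabla w| .
\end{equation}

We apply (\ref{local}) three times. First, $\psi=1$ gives $\|\nabla w\|=O(h^{M-2})$. As $\nabla w$ is uniformly Lipschitz, $\sup|\nabla w|=O(h^{(M-2)/2})=o(h)$. On $B$ we have $\Phi_I^{-1}-\Phi_J^{-1}=(w_a,0)$. Thus the images of the $i$th disc under $\Phi_I$ and $\Phi_J$ are within $o(h)$ of each other, and $f$ is supported in $|\tau|\leq2h$.

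Next let $\psi$ rise from $0$ to $1$ on $[2h,3h]$. Then $f$ drops out of (\ref{local}). Integrating also along $\partial_a$ up to the boundary of $2B$, we find
\begin{equation}\label{outside}
\|w\|_{L^2(|\tau|\geq3h)}+\|\nabla w\|_{L^2(|\tau|\geq3h)}=O(h^{M+2}).
\end{equation}

Finally let $\psi$ rise linearly from $0$ to $1$ on $[-3h,3h]$. This bounds the integral of $|\nabla w|^2$ over $|\tau|\leq3h$ by $Ch\|f+f'\|\|\nabla w\|$. With (\ref{fbound}) and (\ref{outside}) it follows that, for small $h$,
\begin{equation}\label{inside}
\|\nabla w\|\leq Ch^M\sqrt N .
\end{equation}

\smallskip
\textit{Step 4. The contradiction.} We test the equation against short plane waves. Choose $\theta,\chi\in C_c^\infty(\R)$ with $\theta(r)=r^2/2$ for $|r|\leq2|\xi|$, and with $\chi=1$ on $[-3,3]$. Set
\[
\theta_i=\theta\big(\omega\cdot((a,y)-\Phi_I(p_i))/h\big),\qquad \chi_h=\chi(\tau/h),\qquad \sigma=\sum_{i\in I\setminus J}\theta_i\chi_h .
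\]
The null covector $\omega$ is uniformly independent of $d\tau$. Hence $\theta_i\chi_h$ is supported within $Ch$ of $\Phi_I(p_i)$. For $R$ large these supports are disjoint, and the $i$th one meets no image of any other disc. In particular $\|\nabla\sigma\|\leq C\sqrt N$.

Two integrations by parts show that $\int(\ell(\partial)\varphi)(\zeta)\,\theta(\xi\cdot\zeta)\,d\zeta=\ell(\xi)$. Change variables by $\Phi_I$, and use (\ref{divform}) and (\ref{source}). For $i\in I\setminus J$ we obtain
\[
\left|h^{-M}\int f\theta_i\chi_h+G_*W_*^{-1/2}\ell(\xi)\right|\leq C\mu+o(1),
\]
where $G_*$ is the value of $G$ for $X_*$ at $p$. By (\ref{pair}) and (\ref{omega}), for small $\mu$ and $h$,
\begin{equation}\label{lower}
\left|\int(f+f')\sigma\right|\geq ch^MN .
\end{equation}

On the other hand, this integral equals $-\int\widetilde A(\nabla w,\nabla\sigma)$. By (\ref{inside}), replacing $\widetilde A$ with $A_0$ changes it by at most $C\mu h^MN$. Since $\dv(A_0\nabla\theta_i)=0$ by (\ref{omega}), we have
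\[
\int A_0(\nabla w,\nabla\sigma)=\sum_{i\in I\setminus J}\int\big[\theta_iA_0(\nabla w,\nabla\chi_h)-wA_0(\nabla\theta_i,\nabla\chi_h)\big].
\]
The integrands vanish for $|\tau|<3h$, so this is $O(h^M)$ by (\ref{outside}). Thus (\ref{lower}) gives $c\leq C\mu+O(1/N)$. This is false when $\mu<c/C$ and $h$ is small.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2}, and \ref{thm3}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first observe that the sign of the curvature can be prescribed at will. Given a small $k\in C^\infty(\overline D)$, let
\[
\phi=\frac{s_1^2}2-\int_0^{s_2}(s_2-r)k(s_1,r)\,dr,\qquad X^0=(\phi_1,\ s_2,\ s_1\phi_1-\phi),
\]
where subscripts on $\phi$ denote derivatives. For $k=0$ this is the parabolic cylinder. In general it is the graph of a function with gradient $(s_1,-\phi_2)$ and Hessian determinant $-\phi_{22}/\phi_{11}$. Its curvature and area element therefore satisfy
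\begin{equation}\label{curv}
K^0=\frac{k}{\phi_{11}(1+s_1^2+\phi_2^2)^2},\qquad K^0dA=\frac{k\,ds}{(1+s_1^2+\phi_2^2)^{3/2}} .
\end{equation}

The open set $D\setminus E$ is the union of the maximal closed dyadic squares which it contains. We call these \textit{tiles}. In each tile $S$ choose a sequence of discs $\Delta_j=\{|s-c_j|\leq\sqrt{r_j}\}$, whose doubles are disjoint and lie in the interior of $S$, and whose set of accumulation points is exactly $\partial S$. We require $r_j\leq r_*$, for a small absolute constant $r_*$ specified below. Put $H_j=\{|s-c_j|\leq r_j\}$.

Let $k_0\geq0$ be a small smooth function which is positive exactly at those interior points of tiles which lie in no $\Delta_j$. Let $\chi_j\geq0$ be smooth, equal to $1$ on $\Delta_j$, and supported in its double. Summing over the discs in all tiles, set
\[
k=k_0+\sum_j\varepsilon_j\chi_j\left(r_j^{-2}|s-c_j|^2-1\right).
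\]
The $\varepsilon_j>0$ are taken so small that the series converges to a small function in $C^\infty$, and that $\int_S\max(-k,0)<\frac19\int_Sk_0$ for each tile. Then $X^0|_{\Delta_j}$ has the island $H_j$. The curvature is positive on the connected open set $S_+=\operatorname{int}S\setminus\bigcup H_j$, and it vanishes on $\partial S$. Moreover by (\ref{curv}),
\begin{equation}\label{total}
0<\int_SK^0\,dA<2\pi .
\end{equation}

For each $j$ apply Proposition \ref{generic} to the immersions of $\Delta_j$ which are close to $X^0$ and agree with it outside $H_j$. All of these have the same island. We obtain arbitrarily small maps $Z_j$, supported in $H_j$, such that $X^0+Z_j$ has the property stated there. Define
\[
X=X^0+\sum_jZ_j .
\]
We choose $k$ and the $Z_j$ so that the series converges in $C^\infty$, $\|K-K^0\|_{C^1(\Delta_j)}\leq\varepsilon_jr_j$, and $X$ is an embedding in the prescribed neighborhood of the cylinder. We also require that $X^0$ and $X$ lie within a fixed small distance of the cylinder in $C^{10}$. Then $\II$ vanishes nowhere. By the Gauss-Bonnet theorem on each $\Delta_j$, (\ref{total}) holds for $X$ as well.

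By (\ref{curv}), any sequence of discs with $r_j\to0$, taken from any surfaces constructed in this way, satisfies the hypotheses on the metric in Lemma \ref{small}. Along a subsequence, the height functions $\langle X,n(c_j)\rangle$, with $n$ the upward normal, satisfy the remaining hypotheses. Hence if $r_*$ is small enough, $X$ has an aligned height function on every $\Delta_j$.

We claim that each tile $S$ is rigid. Let $X'$ be a $C^2$ isometric immersion of a neighborhood of $S$. If $\II'$ vanished on all of $\partial S$, then the normal $n'$ would be constant there. A fixed vector orthogonal to $n'$ would give a parallel field along $\partial S$, and so $\int_SK\,dA\in2\pi\mathbb Z$, contrary to (\ref{total}). Thus $\II'(p)\neq0$ at some $p\in\partial S$. Since $K(p)=0$, this form has rank one.

Choose discs $\Delta_j\subset S$ converging to $p$. By Lemma \ref{small}, one of the functions $\pm\langle X',n'(p)\rangle$ is aligned on $\Delta_j$ for large $j$. By the choice of $Z_j$ and (\ref{height}), there is a point of $\partial H_j$ at which the kernel of $\II'$ is transverse to $\partial H_j$, and near which $\II'$ is proportional to $\II$ inside $H_j$. The two forms have the same nonzero determinant there. Thus $\II'=\II$, after reversing $n'$ if necessary. Lemma \ref{cont}(b) carries this equality across $\partial H_j$ into $S_+$.

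The set of points of $S_+$ near which $\II'=\II$ is therefore open and nonempty. If it were not all of $S_+$, it would contain an open disc with a boundary point in $S_+$ outside the set, contrary to Lemma \ref{cont}(a). Hence $X'=X$ on $S_+$ after an isometry of $\R^3$. By Lemma \ref{fill} the same is true on every island in $S$, and by continuity on $\partial S$. This proves the claim.

Now let $p\in E$, and let $U$ be the union of the closed dyadic squares of a given small size which contain $p$. This is a rectangle with $p$ in its interior. None of these squares is contained in a tile, and $E$ is nowhere dense. Hence the tiles contained in $U$ are dense in $U$. For any $C^2$ isometric immersion of a neighborhood of $U$ it follows that $\II'=\pm\II$ at each point of $U$. Since $\II$ vanishes nowhere, the sign is constant, and so $U$ is rigid. The same argument applies to $D$.
\end{proof}

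\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\Delta$ be one of the discs $\Delta_j$ above, and let $\mathcal X$ be a small neighborhood of $X|_\Delta$ in the whole space $C^\infty(\Delta,\R^3)$. Each member of $\mathcal X$ has an island and an aligned height function. Take one in the residual set of Proposition \ref{generic}. An isometric immersion $X'$ which is sufficiently $C^2$ close to it also has an aligned height function. Exactly as above, Proposition \ref{generic} and Lemmas \ref{cont} and \ref{fill} show that the two are congruent. In a continuous bending, the set of parameters at which the surface is congruent to the initial one is therefore open, and it is clearly closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For equation (\ref{pgc}), geodesic charts are replaced by Cartesian ones, immersions by graphs, $\II$ by the Hessian, and congruences by the maps $z\mapsto\pm z+\mathrm{const}$. Put $W=1+a^2+v_y^2$, $\mathcal D(z)=\det\partial^2z-KW^2$, and
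\[
F=\left(\int_0^{v_a}K(r,y)\,dr,\ \int_0^{v_y}\frac{dr}{(1+a^2+r^2)^2}\right).
\]
Since $\det\partial^2z=-v_{yy}/v_{aa}$, Lemma \ref{legendre} holds with $W^{-2}$ in place of $W^{-3/2}G$, and with $\alpha=W^{-2}$, $\beta=0$, $\kappa=K$. Lemmas \ref{small}, \ref{cont}, and \ref{fill} follow as before. In the first of these $\partial z_j$ need only be bounded, because $\beta$ and $\kappa$ no longer involve $W$ or $b$. In Proposition \ref{generic} we add $u_I$ to the function defining the graph. This changes the curvature by a positive multiple of $\ell(\partial)u_I$, with the same errors as in (\ref{source}), and the rest of the proof is unaffected.

Carry out the construction above with $E=\{0\}$ and with vertical perturbations $Z_j$, identifying $D$ with a plane domain by $s\mapsto(\phi_1,s_2)$. This gives a smooth graph $z$, whose curvature $K$ has $\int_SK\,dx\,dy>0$ for each tile. Let $z'$ be a $C^2$ solution near $S$. If $\partial^2z'$ vanished on $\partial S$, then $\partial z'$ would be constant there. But $K\,dx\wedge dy$ is the pullback of an exact form under $\partial z'$, so its integral would vanish. Hence $\partial^2z'\neq0$ somewhere on $\partial S$.

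As before, we obtain $\partial^2z'=\lambda\,\partial^2z$ inside some island, near a boundary point with transverse kernel. There $\zeta=\partial z$ may be used as a local coordinate, and $\partial z'$ is a $C^1$ function of $\zeta$ whose Jacobian is $\lambda$ times the identity. So $\lambda$ is constant, and $\partial z'=\lambda\zeta+\zeta_0$. The equation gives
\[
|\lambda|(1+|\zeta|^2)=1+|\lambda\zeta+\zeta_0|^2
\]
on an open set, whence $\lambda=\pm1$ and $\zeta_0=0$. Lemmas \ref{cont} and \ref{fill} now yield $z'=\pm z+\mathrm{const}$ on $S$. Since $\partial^2z$ vanishes nowhere, the sign is the same on all tiles near the origin, and the theorem follows.
\end{proof}

\section{Appendix}\label{sec6}

Here we prove the two lemmas which were postponed. The first proof adapts the double logarithm argument from the theory of mappings of finite distortion \cite{VM}.

\begin{proof}[Proof of Lemma \ref{uc}]
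Define a conjugate function by $dw^*=(A\nabla w)^a\,dy-(A\nabla w)^y\,da$, with $w^*=0$ on the side where $w=0$. Put $\Theta=w+iw^*$ and $\rho=|\Theta|$. The Jacobian of $\Theta$ is $\mathcal J=A(\nabla w,\nabla w)$. Since $A\geq0$ wherever $\nabla w\neq0$, we have $|A\nabla w|^2\leq C\mathcal J$.

Extend $\nu$ as a constant covector. The $C^1$ vector field $A\nu$ is transverse to the arc. Its flow gives $C^1$ coordinates $(s,\tau)$ centered at $P$, in which the arc is $\tau=0$ and $\partial_\tau=A\nu$. Work on a square $|s|,|\tau|\leq2d$ on which $\rho<1/3$. There
\[
|\Theta_\tau|^2\leq C\mathcal J\ \text{ everywhere},\qquad |\Theta_s|^2\leq C\mathcal J\ \text{ for }\ |\tau|\geq d .
\]
The second inequality holds because there either $\Theta=0$ or $A$ is uniformly positive. Let $\chi=\chi_0(s)\chi_0(\tau)$, where $\chi_0\geq0$ is smooth, supported in $(-2d,2d)$, and equal to $1$ on $[-d,d]$. Then $|d\chi\wedge d\Theta|\leq C\sqrt{\mathcal J}$.

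For small $\varepsilon>0$, apply Stokes' theorem to the Lipschitz form
\[
\chi^2\max\left(\frac1{|\log\rho|}-\frac1{|\log\varepsilon|},\,0\right)d\arg\Theta .
\]
This gives
\[
\int_{\rho>\varepsilon}\frac{\chi^2\mathcal J}{\rho^2\log^2\rho}\leq C\int_{\rho>\varepsilon}\frac{\chi\sqrt{\mathcal J}}{\rho|\log\rho|} .
\]
By the Schwarz inequality the left-hand side is bounded independently of $\varepsilon$. Hence for $u_\varepsilon=\log|\log\max(\rho,\varepsilon)|$, the derivative $\partial_\tau u_\varepsilon$ is bounded in $L^2$ on the square $|s|,|\tau|\leq d$. As $u_\varepsilon=\log|\log\varepsilon|$ on $\tau=0$, the function $u_\varepsilon-\log|\log\varepsilon|$ is also bounded in $L^2$ there. It tends to $-\infty$ wherever $\rho\neq0$. Therefore $\rho=0$ on this square.
\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
Let $\varepsilon=h^{M+2}$, and fix an integer $m>2M+4$. Cover $\Sigma$ by $O(\varepsilon^{-2/m})$ discs, on each of which every $\nabla v_I$ is within $\varepsilon/4$ of its Taylor polynomial of degree $m-1$ at the center. Round the coefficients of these polynomials to integer multiples of a small constant times $\varepsilon$. This sorts the sets $I$ into
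\[
\exp\big(O(\varepsilon^{-2/m}|\log\varepsilon|)\big)=\exp(o(N))
\]
classes, such that $|\nabla v_I-\nabla v_J|\leq\varepsilon$ on $\Sigma$ whenever $I$ and $J$ are in the same class. For small $h$, some class has more than $2^Ne^{-N/8}$ members. By Hoeffding's inequality, at most $2^Ne^{-N/8}$ sets differ from a given one in fewer than $N/4$ elements. So this class contains two sets whose symmetric difference has at least $N/4$ elements. Interchanging them if necessary, we obtain (\ref{pair}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Efimov} N. V. Efimov, \textit{Qualitative problems of the theory of deformation of surfaces}, Uspekhi Mat. Nauk \textbf{3} (1948), no. 2, 47--158.

\bibitem{Friedrichs} K. O. Friedrichs, \textit{Symmetric positive linear differential equations}, Comm. Pure Appl. Math. \textbf{11} (1958), 333--418.

\bibitem{Han} Q. Han, \textit{On the isometric embedding of surfaces with Gauss curvature changing sign cleanly}, Comm. Pure Appl. Math. \textbf{58} (2005), 285--295.

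\bibitem{HanHong} Q. Han and J.-X. Hong, \textit{Isometric Embedding of Riemannian Manifolds in Euclidean Spaces}, Math. Surveys Monogr. \textbf{130}, Amer. Math. Soc., 2006.

\bibitem{HanKhuri} Q. Han and M. Khuri, \textit{On the local isometric embedding in $\R^3$ of surfaces with Gaussian curvature of mixed sign}, Comm. Anal. Geom. \textbf{18} (2010), 649--704.

\bibitem{HW} P. Hartman and A. Wintner, \textit{On the fundamental equations of differential geometry}, Amer. J. Math. \textbf{72} (1950), 757--774.

\bibitem{HopfSchilt} H. Hopf and H. Schilt, \textit{\"Uber Isometrie und stetige Verbiegung von Fl\"achen}, Math. Ann. \textbf{116} (1939), 58--75.

\bibitem{Khuri1} M. Khuri, \textit{Counterexamples to the local solvability of Monge-Amp\`ere equations in the plane}, Comm. Partial Differential Equations \textbf{32} (2007), 665--674.

\bibitem{Khuri2} M. Khuri, \textit{Boundary value problems for mixed type equations and applications}, Nonlinear Anal. \textbf{74} (2011), 6405--6415.

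\bibitem{KT} A. N. Kolmogorov and V. M. Tikhomirov, \textit{$\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces}, Uspekhi Mat. Nauk \textbf{14} (1959), no. 2, 3--86.

\bibitem{Lin1} C.-S. Lin, \textit{The local isometric embedding in $\R^3$ of 2-dimensional Riemannian manifolds with nonnegative curvature}, J. Differential Geom. \textbf{21} (1985), 213--230.

\bibitem{Lin2} C.-S. Lin, \textit{The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly}, Comm. Pure Appl. Math. \textbf{39} (1986), 867--887.

\bibitem{LMP} D. Lupo, C. S. Morawetz, and K. R. Payne, \textit{On closed boundary value problems for equations of mixed elliptic-hyperbolic type}, Comm. Pure Appl. Math. \textbf{60} (2007), 1319--1348.

\bibitem{Meziani} A. Meziani, \textit{Nonrigidity of a class of two dimensional surfaces with positive curvature and planar points}, arXiv:0910.0572.

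\bibitem{Morawetz} C. S. Morawetz, \textit{On the non-existence of continuous transonic flows past profiles I}, Comm. Pure Appl. Math. \textbf{9} (1956), 45--68.

\bibitem{NY} N. Nadirashvili and Y. Yuan, \textit{Improving Pogorelov's isometric embedding counterexample}, Calc. Var. Partial Differential Equations \textbf{32} (2008), 319--323. See also arXiv:math/0208127.

\bibitem{Nirenberg1} L. Nirenberg, \textit{On nonlinear elliptic partial differential equations and H\"older continuity}, Comm. Pure Appl. Math. \textbf{6} (1953), 103--156.

\bibitem{Nirenberg2} L. Nirenberg, \textit{Rigidity of a class of closed surfaces}, in Nonlinear Problems, Univ. of Wisconsin Press, 1963, 177--193.

\bibitem{Nirenberg3} L. Nirenberg, \textit{On a question of Hans Lewy}, Russian Math. Surveys \textbf{29} (1974), no. 2, 251--262.

\bibitem{OpenAI} OpenAI, \textit{A smooth metric with no local isometric immersion into three-space}, preprint, September 2026, github.com/openai/math.

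\bibitem{Sabitov} I. Kh. Sabitov, \textit{Local theory of bendings of surfaces}, in Geometry III, Encyclopaedia Math. Sci. \textbf{48}, Springer, 1992.

\bibitem{Schulz} F. Schulz, \textit{Regularity Theory for Quasilinear Elliptic Systems and Monge-Amp\`ere Equations in Two Dimensions}, Lecture Notes in Math. \textbf{1445}, Springer, 1990.

\bibitem{VM} E. Villamor and J. J. Manfredi, \textit{An extension of Reshetnyak's theorem}, Indiana Univ. Math. J. \textbf{47} (1998), 1131--1145.

\end{thebibliography}

\end{document}
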